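# Gromov–Witten invariants of surfaces of general type: a proof of the Kiem–Li conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a minimal surface of general type with $p_g>0$. Kiem and Li conjectured that its Gromov–Witten invariants are the localized invariants of a spin curve of genus $K_S^2+1$ and parity $\chi(\mathcal O_S)$. We prove this with no assumption on the canonical divisor. We show that any canonical divisor, reduced or not, can be smoothed by deforming an analytic neighbourhood together with its two-form. A real cosection argument shows that these deformations preserve the invariants.

## 1. Introduction

Let $S$ be a minimal complex projective surface of general type with $p_g>0$ and canonical class $K$. Let $\mathfrak M=\mathfrak M_{g,n}$ be the stack of prestable curves. For $\kappa\in H^*(\mathfrak M,\mathbb Q)$, $\gamma_i\in H^*(S)$ and $0\ne\beta\in H_2(S,\mathbb Z)$, put
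$$\langle\kappa;\gamma_1,\dots,\gamma_n\rangle^S_{g,\beta}=\int_{[\overline M_{g,n}(S,\beta)]^{\rm vir}}\kappa\prod_i\mathrm{ev}_i^*\gamma_i .$$
The classes $\kappa$ include descendants, Hodge classes and all pullbacks from $\overline M_{g,n}$.

A *spin curve* $(\Sigma,L)$ is a smooth connected projective curve with a square root $L$ of $K_\Sigma$. Its *parity* is $h^0(L)\bmod 2$. The total space of $L$ has a tautological two-form vanishing on the zero section. Cosection localization [KL1, KL3] gives a virtual class on $\overline M_{g,n}(\Sigma,d)$, and hence invariants $\langle\cdots\rangle^{\Sigma,L}_{g,d}$.

### Previous results

Kiem and Li conjectured in 2007 that these invariants compute those of $S$ ([KL1, Conjecture 1.2]; see also [KL2]).

- For $S$ with a **smooth** canonical divisor, this was proved by Lee and Parker [LP] symplectically and by Kiem and Li [KL1] algebraically.
- In [KL1], Kiem and Li announced it for a wider class, including surfaces with a **reduced** canonical divisor, by deforming an analytic neighbourhood.

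The general statement is still cited as a conjecture in [GKLS], and I know of no proof of it.

### New results

**Theorem A.** *Let $S$ be any minimal surface of general type with $p_g>0$. Let $(\Sigma,L)$ be any spin curve of genus $K^2+1$ and parity $\chi(\mathcal O_S)$.*

1. *The invariants of $S$ in a class $\beta\neq0$ vanish unless $\beta=dK$ for an integer $d>0$.*
2. *There is a graded ring homomorphism $\rho:H^*(S,\mathbb Z)\to H^*(\Sigma,\mathbb Z)$ with $\int_\Sigma\rho(\gamma)=\int_SK\cup\gamma$ for all $\gamma$.*
3. *For every such $\rho$ and all $d>0$,*
$$\langle\kappa;\gamma_1,\dots,\gamma_n\rangle^S_{g,dK}=\langle\kappa;\rho(\gamma_1),\dots,\rho(\gamma_n)\rangle^{\Sigma,L}_{g,d}.$$

The map $\rho$ is unique outside degree one, and by (3) its choice in degree one is immaterial. Taking $\kappa$ to be a monomial in $\psi$-classes gives the conjecture.

**Corollary.** *The Maulik–Pandharipande formulas [MP] hold for every such $S$. For $\gamma_i\in H^2(S)$,*
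$$\Big\langle\prod_{i=1}^n\tau_{k_i}(\gamma_i)\Big\rangle^{\bullet}_{K}=(-1)^{\chi(\mathcal O_S)}\prod_i(K\cdot\gamma_i)\frac{k_i!}{(2k_i+1)!}(-2)^{-k_i},$$
$$\Big\langle\prod_{i=1}^n\tau_{k_i}(\gamma_i)\Big\rangle^{\bullet}_{2K}=(-1)^{\chi(\mathcal O_S)}\,2^{K^2+n}\prod_i(K\cdot\gamma_i)\frac{k_i!}{(2k_i+1)!}(-2)^{k_i}.$$

Here $\bullet$ allows disconnected domains with no contracted connected component. The corollary follows from Theorem A and the same formulas for spin curves [KL1, KL2].

Call a compact effective divisor $D$ *numerically connected* if $A\cdot B>0$ whenever $D=A+B$ with $A,B$ effective and nonzero. The main geometric input is the following.

**Theorem B.** *Let $\theta$ be a holomorphic two-form on a complex surface $U$, with compact, numerically connected zero divisor $D\neq 0$. Finitely many successive small deformations of the germ of $(U,\theta)$ along its zero divisor make that divisor smooth, reduced and connected.*

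These deformations need not extend to a compact surface. Section 6 gives a rigid surface all of whose canonical divisors are non-reduced.

### Method and credit

We use the idea of Savvas [Sa1, Sa2] that a cosection localized class can be computed in Borel–Moore homology from *real* data, by intersecting the normal cone with the graph of the dual of a real cosection. That idea builds on the topological construction in [KL1].

It is needed here for the following reason. In Theorem B, nothing forces the periods of $\theta_t$ on the components of $D$ to remain zero. The cone of the family then need not lie in the kernel of the cosection, so the deformation invariance theorem of [KL1, KL3] does not apply. With a real cosection, the inequality $\operatorname{Re}\sigma\le0$ suffices, and it holds along suitable real arcs.

The strategy of deforming a neighbourhood is Kiem and Li's, and regluing neighbourhoods of curves is also central in [Pa]. Lemma 4.1 is a version of the period identity in [LP] and of the "locked" cosections of [KP]. The half-spaces in Section 4 are those of the Fourier–Sato transform, which Kinjo [Ki] applied to virtual classes.

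## 2. Pairs and their deformations

A *pair* $(U,\theta)$ is a complex surface with a holomorphic two-form whose zero divisor $D=\sum m_iC_i$ is compact and nonempty. Only the germ along $D$ matters. We write $K=K_U\cong\mathcal O(D)$ and
$$G=D-D_{\rm red}=\sum(m_i-1)C_i .$$

A *deformation* is a holomorphic submersion $\mathcal U\to\Delta$ over a disc, with a section $\Theta$ of $K_{\mathcal U/\Delta}$, whose fibre over $0$ is this germ. Write $\mathcal D$ for the zero divisor of $\Theta$, and $(U_t,\theta_t,D_t)$ for the fibres. Shrinking $\mathcal U$ around $D$ and then shrinking $\Delta$, we always arrange the following.

- The divisor $\mathcal D$ is proper and flat over $\Delta$. Indeed, for small $t$ it misses the boundary of a relatively compact neighbourhood of $D$.
- For each $i$ there is a closed surface $T_i\subset\mathcal U$ meeting $|D|$ transversally in a single general point of $C_i$, with $T_i\cap\mathcal D$ finite over $\Delta$. Since ampleness is open, a multiple of $\sum T_i$ embeds $\mathcal D$ in $\mathbb P^N\times\Delta$.
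- There is a $C^\infty$ trivialization $\mathcal U\cong U\times\Delta$, where $U$ deformation retracts onto $|D|$.

The last condition gives homotopy equivalences $r_t:U_t\to|D|$. They identify $H_2(U_t,\mathbb Z)$ with $\bigoplus\mathbb Z[C_i]$, preserve intersection numbers, and send $[D_t]$ to $[D]$.

**Lemma 2.1.** *A nonzero effective divisor supported on $D_t$ has class $\sum a_i[C_i]$, where the $a_i$ are nonnegative and not all zero. If $D$ is numerically connected, so is $D_t$.*

*Proof.* The coefficient $a_i$ is the intersection number with $T_i$, so $a_i\ge0$. Ampleness gives $\sum a_i>0$. Hence a decomposition $D_t=A_t+B_t$ into nonzero effective divisors gives such a decomposition $D=A+B$, with $A\cdot B=A_t\cdot B_t$. ∎

**Lemma 2.2.** *The parity of $h^0(D_t,K_{U_t}|_{D_t})$ is locally constant in $t$.*

*Proof.* This is Mumford's argument [Mu], which does not need reducedness. Put $L_t=K_{U_t}|_{D_t}$. Adjunction and $\theta_t$ give $L_t^2\cong\omega_{D_t}$, so $\chi(L_t)=0$ by Serre duality.

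Let $P$ be the divisor cut on $D_t$ by a large multiple of $\sum T_i$. Then $H^1(L_t(P))=H^0(L_t(-P))=0$. The space $H^0(L_t(P)/L_t(-P))$ has dimension $2\deg P$. It carries a nondegenerate symmetric form, given by multiplication into $\omega_{D_t}(2P)/\omega_{D_t}$ followed by the sum of residues.

The subspaces $H^0(L_t(P))$ and $H^0(L_t/L_t(-P))$ are isotropic of dimension $\deg P$. Their intersection is $H^0(L_t)$. The ambient space and these two subspaces form vector bundles as $t$ varies. The parity of the dimension of the intersection of two maximal isotropic subbundles is locally constant. ∎

## 3. Smoothing the divisor

We perturb $\theta$ away from one small disc in each $C_i$, and then fill the discs back in. Filling in is obstructed when $m_i>1$. Numerical connectedness will show that there are more parameters than obstructions.

### 3.1. Charts

Choose a smooth point $p_i$ of $D_{\rm red}$ on each $C_i$. Choose disjoint closed coordinate bidiscs $P_i=\{|x|\le\varepsilon_0,\ |y|\le4\}$ centred at $p_i$, on which
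$$\theta=x^{m_i}\,dx\wedge dy .$$
To obtain them from $\theta=x^mu(x,y)\,dx\wedge dy$, take an $(m+1)$-st root of $(m+1)\int_0^xs^mu(s,y)\,ds$ as the new $x$, and rescale.

The curve $|D|\setminus\{p_i\}$ has no compact irreducible component, so it is Stein. By Siu's theorem [Siu] it has a Stein neighbourhood $\Omega'$ disjoint from the sets $P_i\cap\{|x|=\varepsilon_0\}$. Choose a Stein open set $\Omega\Subset\Omega'$ containing the compact set $|D|\setminus\bigcup(P_i\cap\{|y|<1/2\})$. Put
$$U^\circ=\Omega\setminus\bigcup_i\big(P_i\cap\{|y|\le1\}\big),\qquad R=\{1<|y|<2\},\qquad A_i=\{|x|<\varepsilon\}\times R\subset P_i .$$
Here $\varepsilon$ is so small that $\overline{A_i}\subset\Omega$. We write $H^\infty$ for Banach spaces of bounded holomorphic functions.

### 3.2. A normal form

**Lemma 3.1.** *Let $m=m_i$. For small $f\in H^\infty(A_i)$ there are $X_f\in H^\infty(A_i)$ and $a_0,\dots,a_{m-2}\in H^\infty(R)$, depending holomorphically on $f$, such that*
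$$(x^m+f)\,dx\wedge dy=\Big(X_f^m+\sum_{j\le m-2}a_j(y)X_f^j\Big)\,dX_f\wedge dy .$$
*At $f=0$ we have $X_f=x$ and $a_j=0$. The derivative of $f\mapsto\sum a_jx^j$ at $0$ is reduction modulo $x^{m-1}$.*

*Proof.* First omit $y$. For a polynomial $q$ of degree less than $m$ and $X\in H^\infty(|x|<\varepsilon)$, consider
$$(q,X)\longmapsto \frac{X^{m+1}}{m+1}+q(X)\in H^\infty(|x|<\varepsilon).$$
Its derivative at $(0,x)$ is $(q,v)\mapsto q+x^mv$, which is an isomorphism. Apply its local inverse to $x^{m+1}/(m+1)+\int_0^xf$. Differentiating the resulting identity in $x$ gives the claim, with $\sum a_jX^j=q'(X)$.

Now do this for each $y\in R$. The resulting maps of $f$ are locally bounded and are holomorphic after evaluation at each point, so they are holomorphic. Derivatives in $y$ disappear on wedging with $dy$. ∎

Let $F$ be the Banach space of tuples
$$z=\Big(\sum_{j\le m_i-2}z_{ij}(y)\,x^j\,dx\wedge dy\Big)_i ,$$
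where each $z_{ij}$ is bounded and holomorphic on $|y|>1$ and vanishes at $\infty$. If $D$ is reduced, then $F=0$.

Let $\eta$ be a holomorphic two-form on $U^\circ$ that is small on the $A_i$. Apply Lemma 3.1 to $\theta+\eta$ on each $A_i$, and let $\Phi(\eta)\in F$ consist of the negative Laurent parts of the $a_j$. Taking negative parts is a bounded operation on $H^\infty(R)$. So $\Phi$ is holomorphic in the restrictions $\eta|_{A_i}$.

**Lemma 3.2.** *Let $\eta_t$ be a holomorphic family of two-forms on $U^\circ$, also holomorphic in $t$ for the sup norm on each $A_i$. Suppose $\eta_0=0$ and $\Phi(\eta_t)=0$. Then $(U^\circ\times\Delta,\theta+\eta_t)$ extends, for small $t$, to a deformation of $(U,\theta)$.*

*Proof.* The coefficients $a_j(y,t)$ extend holomorphically to $|y|<2$. Give
$$N_i=\{|X|<\varepsilon/4,\ |y|<2\}\times\Delta$$
the relative form $(X^{m_i}+\sum a_j(y,t)X^j)\,dX\wedge dy$.

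For small $t$, the map $x\mapsto X_t(x,y)$ is injective on $|x|<\varepsilon/2$, and its image contains $|X|<\varepsilon/4$. Its inverse is an open embedding of $N_i\cap\{|y|>1\}$ into $U^\circ\times\Delta$ that matches the forms. Glue along these embeddings.

The result is Hausdorff. Indeed, if a sequence in the overlap converges in $N_i$ to a point outside the overlap, then $|y|\to1$, so it has no limit in $U^\circ\times\Delta$. The central fibre is a neighbourhood of $D$ in $(U,\theta)$. ∎

### 3.3. The index

Let $B$ be the vector space of sections of $K|_G$ over $G\cap U^\circ$ whose coefficients are bounded on $R$ in every chart. Let $\Lambda:B\to F$ take negative Laurent parts.

**Lemma 3.3.** *The map $\Lambda$ has finite-dimensional kernel and cokernel, and*
$$\operatorname{ind}\Lambda\ \ge\ \tfrac12\,G\cdot D_{\rm red}.$$

*Proof.* Cover $G$ by $G\cap U^\circ$ and the thickened discs $|y|<2$. A section in $B$ extends over the discs exactly when its negative parts vanish. Thus $\ker\Lambda=H^0(G,K|_G)$.

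An element $z\in F$ is a Čech cocycle for this cover. If its class vanishes, then $z=s_1-s_2$, with $s_1$ defined on $G\cap U^\circ$ and $s_2$ on the discs. The section $s_1$ is holomorphic across $|y|=2$ and equals $z+s_2$ near $|y|=1$. Hence $s_1\in B$ and $\Lambda s_1=z$. It follows that $\dim\operatorname{coker}\Lambda\le h^1(G,K|_G)$.

Finally, Riemann–Roch and adjunction give
$$\chi(K|_G)=K\cdot G-\tfrac12G\cdot(G+K)=\tfrac12G\cdot(D-G).\qquad∎$$

**Lemma 3.4.** *There are a Banach space $E$ and a linear map $e\mapsto\eta_e\in H^0(U^\circ,K)$ such that:*

1. *the map is continuous for compact convergence on $U^\circ$ and for the sup norm on each $A_i$;*
2. *the restriction $e\mapsto\eta_e|_G$ is a bijection $E\to B$.*

*Proof.* Choose a smooth function $\varphi(y)$ equal to $1$ on $|y|\le3$ and compactly supported in $|y|<4$. For $z\in F$, the form $\bar\partial\varphi\wedge z$ extends by zero to a smooth $\bar\partial$-closed $(2,1)$-form on $\Omega'$.

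The set $\Omega$ is Stein and relatively compact in the Stein manifold $\Omega'$. By Hörmander's theorem [De, VIII.6], the $L^2$-minimal solution $u_z$ of $\bar\partial u_z=\bar\partial\varphi\wedge z$ on $\Omega$ exists and is a bounded linear function of $z$. Put
$$Tz=\varphi z-u_z\in H^0(U^\circ,K).$$
Then $T$ has the continuity required in (1).

The forms $u_z$ are holomorphic on a fixed neighbourhood of each $\overline{A_i}$. By Montel's theorem, $z\mapsto u_z|_{A_i}$ is a compact operator. Writing $\overline Tz=(Tz)|_G$, we obtain
$$\Lambda\overline T=\mathrm{id}_F+\text{a compact operator}.$$
Together with Lemma 3.3, this shows that $\overline T:F\to B$ has finite-dimensional kernel and cokernel.

Let $s\in B$ and $z=\Lambda s$. On $1<|y|<3$ we have $s-\overline Tz=(s-z)+u_z|_G$, and $s-z$ extends to $|y|<3$. Thus $s-\overline Tz$ extends to $G\cap\Omega$. By Cartan's Theorem B it lifts to $H^0(\Omega,K)$.

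We can therefore choose a finite-dimensional subspace $W\subset H^0(\Omega,K)$ that restricts isomorphically to a complement of $\overline T(F)$ in $B$. Choose a closed complement $F'$ of $\ker\overline T$ in $F$. Take $E=F'\oplus W$ and $\eta_{(z,\omega)}=Tz+\omega$. ∎

### 3.4. Proof of Theorem B

**Step 1: decreasing $G$.** Suppose $G\ne0$. Numerical connectedness gives $G\cdot D_{\rm red}>0$.

The map $e\mapsto\Phi(\eta_e)$ is holomorphic near $0\in E$. By Lemma 3.1, its derivative at $0$ is $e\mapsto\Lambda(\eta_e|_G)$. By Lemmas 3.3 and 3.4, this derivative is Fredholm of positive index.

By the implicit function theorem, the zero set near $0$ is cut out of a finite-dimensional complex manifold by fewer equations than its dimension. It therefore contains a holomorphic arc
$$e(t)=t^ke_k+O(t^{k+1}),\qquad k\ge1,\quad e_k\ne0 .$$
Lemma 3.2 gives a deformation with $\Theta=\theta+\eta_{e(t)}$ on $U^\circ\times\Delta$.

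Put $\mathcal G=\mathcal D-\mathcal D_{\rm red}$, with fibres $\mathcal G_t$. For small $t\ne0$ the fibre of $\mathcal D_{\rm red}$ is reduced, so $\mathcal G_t=D_t-(D_t)_{\rm red}$. At $t=0$ we have $\mathcal G_0\le G$.

We claim that $\mathcal G_0\ne G$. Locally on $U^\circ\times\Delta$, factor the coefficient of $\Theta$ into irreducibles as $\prod g_j^{n_j}$, up to a unit. Then $\partial_t\Theta$ is divisible by $\prod g_j^{n_j-1}$, the equation of $\mathcal G$. No $g_j$ divides $t$, so the holomorphic form $t^{1-k}\partial_t\Theta$ is divisible by it too.

Setting $t=0$ shows that $\eta_{e_k}$ vanishes on $\mathcal G_0\cap U^\circ$. By Lemma 3.4(2), it does not vanish on $G\cap U^\circ$. This proves the claim.

**Step 2: termination.** Choose a linear form $\ell:H_2(|D|,\mathbb Z)\to\mathbb Z$ that is positive on every $[C_i]$. For small $t\ne0$,
$$\ell\big(r_{t*}[D_t-(D_t)_{\rm red}]\big)=\ell[\mathcal G_0]<\ell[G].$$
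By Lemma 2.1, $D_t$ is numerically connected and $\ell\circ r_{t*}$ is positive on its components. Induction on $\ell[G]$ therefore brings us to a pair with reduced divisor.

**Step 3: the reduced case.** Now $F=0$, and the singular points of $D$ form a finite subset of $U^\circ$. Choose $\eta\in H^0(\Omega,K)$ nonzero at these points, and apply Lemma 3.2 to $t\eta$.

The surface $\mathcal D$ is smooth along $D$, because $\partial_t\Theta\ne0$ at the singular points of $D$. The critical values of the proper map $\mathcal D\to\Delta$ are then discrete near $0$. So $D_t$ is smooth and reduced for small $t\ne0$. It is connected by Lemma 2.1. ∎

## 4. Deformation invariance by a real cosection

### 4.1. Standard facts

Fix a deformation as in Section 2 and a class $0\ne b\in H_2(U,\mathbb Z)$. Let $M$ be the complex analytic Deligne–Mumford stack of $n$-pointed genus $g$ stable maps of class $b$ to the fibres $U_t$.

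We use the normal cone formalism of [BF, §§4–7] in the analytic category, for which see [Si, §1] and [Pa, Appendix A]. These constructions need compact source curves, but not a compact target. The facts used are the following.

**(F1)** The map $M\to\mathfrak M\times\Delta$ has a deformation to the normal cone $\mathfrak W\to\mathfrak M\times\Delta\times\mathbb C$. Let $\lambda$ be the last coordinate. The map is an isomorphism over $\lambda\ne0$, and $\{\lambda=0\}$ is a Cartier divisor, the relative intrinsic normal cone $\mathfrak C$. The corresponding stacks $\mathfrak C_t\subset\mathfrak W_t$ for $M_t\to\mathfrak M$ are closed substacks of the fibres of $\mathfrak C\subset\mathfrak W$ over $t$.

**(F2)** The usual obstruction theory gives a closed embedding of $\mathfrak C$ in the vector bundle stack
$$\mathfrak E=h^1/h^0(R\pi_*f^*T_{\mathcal U/\Delta}),$$
compatible with restriction to each $t$. The points of $\mathfrak E$ over $f:C\to U_t$ are the elements of $H^1(C,f^*TU_t)$.

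**(F3)** A holomorphic arc in $\mathfrak W$ with parameter $\xi$ and $\lambda=\xi^k$ gives an arc in $\mathfrak M\times\Delta$, together with a lift to $M$ modulo $\xi^k$. Its value at $0$, as a point of $\mathfrak E$, is the obstruction to lifting modulo $\xi^{k+1}$. This obstruction is the Čech class of the differences of local lifts of the map.

In a chart where $M$ has ideal $I$, such an arc pulls $I$ back into $(\xi^k)$, and its value at $0$ is the induced map $I\to(\xi^k)/(\xi^{k+1})$. So (F3) is the description of obstructions in [BF, §4].

**(F4)** Locally closed subsets of these stacks have rational Borel–Moore homology $H_*$, defined as cohomology with supports of the dualizing complex (see [Pa, Kh]). It has closed pushforward, smooth pullback, localization sequences and homotopy invariance for vector bundle stacks. The class $[\mathfrak C_t]$ is the boundary of $[\mathfrak M\times(0,\infty)]$ in the localization sequence of $\mathfrak W_t\cap\{\lambda\in[0,\infty)\}$.

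The Kiem–Li cosection is the fibrewise linear holomorphic function $\sigma:\mathfrak E\to\mathbb C$ given by
$$H^1(C,f^*TU_t)\longrightarrow H^1(C,\omega_C)=\mathbb C,$$
induced by $v\mapsto\theta_t(df(\cdot),v)$. Let $Z\subset M$ be the locus where this linear form is zero.

By Serre duality, $f\in Z$ exactly when the sheaf map $f^*TU_t\to\omega_C$ is zero. This says that every noncontracted component maps into $D_t$. Since $C$ is connected and $b\ne0$, it is equivalent to $f(C)\subset|D_t|$. The embedding $\mathcal D\subset\mathbb P^N\times\Delta$ then shows that $Z$ is proper over $\Delta$.

### 4.2. The cosection and the period

Put
$$w(t)=\int_b\theta_t .$$
If $w(t)\ne0$, then $M_t$ is empty.

The function $w$ is holomorphic. To see this, lift $\Theta$ to a smooth $(2,0)$-form $\tilde\Theta$ on $\mathcal U$, and lift $\partial/\partial\bar t$ to a $(0,1)$ vector field $v$. Then $\partial w/\partial\bar t=\int_b(\iota_vd\tilde\Theta)|_{U_t}$. This vanishes because $\iota_v\partial\tilde\Theta=0$ and $\bar\partial\tilde\Theta$ is divisible by $dt$.

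**Lemma 4.1.** *After multiplying $\sigma$ by a universal nonzero constant, the function $w(t)/\lambda$ extends continuously to $\mathfrak W$, with value $\sigma$ on $\mathfrak C$.*

*Proof.* In a chart of $\mathfrak W$, the closure of the graph of $w/\lambda$ in $\mathfrak W\times\mathbb P^1$ is analytic. Each of its points over $\lambda=0$ is the centre of a holomorphic arc on which $\lambda=\xi^k$ for some $k\geq 1$. Since $\mathbb P^1$ is compact, it suffices to compute the limit of $w/\lambda$ along such arcs.

By (F3), the arc gives a family of nodal curves $C_\xi$, a function $t(\xi)$, and a map to $\mathcal U$ modulo $\xi^k$ extending some $f:C_0\to U_{t(0)}$.

Cover $C_0$ by finitely many open sets $O_a$ of the total space on which this map has holomorphic lifts $f_a$ over $t(\xi)$. Arrange that each node has a neighbourhood meeting only one $O_a$. In fibre coordinates,
$$f_{a'}-f_a=\xi^ko_{aa'}+O(\xi^{k+1}).$$
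By (F3), the cocycle $(o_{aa'})$ represents the centre $o\in\mathfrak E$ of the arc.

Patch the $f_a$ with a partition of unity $\varphi_a$, by averaging in a Euclidean embedding of $U$ and retracting to $U$. We get smooth maps $\tilde f_\xi:C_\xi\to U_{t(\xi)}$ of class $b$. They are holomorphic on fixed neighbourhoods of the nodes. Elsewhere,
$$\tilde f_\xi=f_a+\xi^kv_a+O(|\xi|^{k+1}),\qquad v_a=\sum_{a'}\varphi_{a'}o_{aa'},$$
with the same estimate for first derivatives along the curves.

Thus $\bar\partial\tilde f_\xi=\xi^k\nu+O(|\xi|^{k+1})$, where $\nu=\bar\partial v_a$ is a Dolbeault representative of $o$, up to a universal sign. Since $\theta_t$ has type $(2,0)$,
$$w(t(\xi))=\int_{C_\xi}\theta_{t(\xi)}(\partial\tilde f_\xi\wedge\bar\partial\tilde f_\xi)=\xi^k\int_{C_0}\theta_{t(0)}(\partial f\wedge\nu)+O(|\xi|^{k+1}).$$
The last integral is a universal nonzero multiple of $\sigma(o)$. ∎

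We use this normalization from now on. Rescaling a cosection does not change the Kiem–Li class. If $M_t$ is nonempty then $w(t)=0$, so the lemma shows that $\sigma=0$ on $\mathfrak C_t$. It need not vanish on $\mathfrak C$.

### 4.3. The localized class

Put
$$\mathfrak E^-=\{\operatorname{Re}\sigma\le0\}\subset\mathfrak E .$$
Over $M\setminus Z$, this is locally a bundle of closed real half-spaces modulo a vector bundle. A closed half-space has zero Borel–Moore homology. For every closed subset $N\subset M$, the localization sequence and homotopy invariance therefore give
$$H_*(\mathfrak E^-|_N)\ \xleftarrow{\ \cong\ }\ H_*(\mathfrak E|_{N\cap Z})\ \cong\ H_{*-2\operatorname{rk}\mathfrak E}(N\cap Z).\tag{1}$$
These isomorphisms commute with enlarging $N$. Define $[M_t]^{\rm loc}\in H_*(Z_t)$ as the image of $[\mathfrak C_t]$ under (1). It depends only on a neighbourhood of $Z_t$ in $M_t$, hence only on the germ of $(U_t,\theta_t)$ along $D_t$.

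For a quasi-projective pair this is the Kiem–Li class. In that case $\mathfrak E=[V_1/V_0]$ globally, and the cone pulls back to a cone $C\subset V_1$. A Hermitian metric gives a section $\sigma^\vee$ of $V_1$ with $\sigma(\sigma^\vee)=|\sigma|^2$. Its graph meets $\{\operatorname{Re}\sigma\le0\}$ only over $Z$, where it is the zero section. So intersection with this graph is the map (1), and
$$[M]^{\rm loc}=[C]\cap[\Gamma_{\sigma^\vee}].$$
This is the formula used in [Sa1, Sa2] and the topological definition of [KL1, §2.2]. It agrees with the algebraic definition by [KL3, Appendix]. For a projective surface, its pushforward to $M$ is the usual virtual class.

For a pair $(U,\theta)$ and $0\ne b\in H_2(|D|,\mathbb Z)$, apply this construction to the constant deformation and put
$$I_b(U,\theta)=\mathrm{ev}_*\big(\kappa\cap[M_0]^{\rm loc}\big)\in H_*(|D|^n,\mathbb Q).$$
We suppress $g$, $n$ and $\kappa$ from the notation.

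**Proposition 4.2.** *For every deformation as in Section 2, every $t\in\Delta$ and every $b\neq0$,*
$$I_b(U,\theta)=\sum_{b'\in H_2(|D_t|,\mathbb Z),\ r_{t*}b'=b}(r_t^{\times n})_*I_{b'}(U_t,\theta_t).$$

*Proof.* Since $Z_t$ is compact, the sum is finite. It is the image $J(t)$ of $\kappa\cap[M_t]^{\rm loc}$ in the ordinary homology of $U^n\simeq|D|^n$. We must show that $J$ is constant.

Let $\gamma\subset\Delta$ be a compact arc on which $\operatorname{Re}w\le0$. By Lemma 4.1, the set
$$\big(\mathfrak M\times\gamma\times(0,\infty)\big)\ \cup\ \big(\mathfrak C\cap\mathfrak E^-|_\gamma\big)$$
is closed in $\mathfrak W$. Its localization sequence gives a boundary map
$$\partial:H_{*+1}\big(\mathfrak M\times\gamma\times(0,\infty)\big)\longrightarrow H_*(\mathfrak E^-|_\gamma).$$

For $t\in\gamma$, this closed set contains $\mathfrak W_t\cap\{\lambda\in[0,\infty)\}$. By (F4) and naturality,
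$$\partial[\mathfrak M\times\{t\}\times(0,\infty)]=[\mathfrak C_t].$$
The left side is independent of $t\in\gamma$. By (1), the classes $[M_t]^{\rm loc}$ all have the same image in the homology of the compact stack $Z|_\gamma$. Hence $J$ is constant on $\gamma$.

If $w\equiv0$, every arc is allowed and we are done.

Otherwise we show that $J\equiv0$. If $w(t)\ne0$, then $M_t$ is empty and $J(t)=0$. If $w(t)=0$, write $w=s^k$ in a local coordinate $s$ centred at $t$. There is an arc starting at $t$ on which $w$ is real and negative except at $t$. Since $J$ vanishes at the other end of this arc, $J(t)=0$. ∎

## 5. Proof of Theorem A

We first prove a local statement. Write $I_d(\Sigma,L)$ for the invariant of the total space of $L$, with its tautological form, in class $d[\Sigma]$.

**Theorem 5.1.** *Let $(U,\theta)$ be a pair with numerically connected divisor $D$. There are a spin curve $(\Sigma,L)$, of genus $D^2+1$ and parity $h^0(D,K|_D)$, and a continuous map $\iota:\Sigma\to|D|$ with $\iota_*[\Sigma]=[D]$, such that for all $g,n,\kappa$ and $b\ne0$,*
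$$I_b(U,\theta)=\begin{cases}(\iota^{\times n})_*I_d(\Sigma,L)&\text{if } b=d[D],\ d\in\mathbb Z_{>0},\\[2pt]0&\text{otherwise.}\end{cases}$$

*Proof.* Theorem B leads to a pair $(U',\theta')$ with smooth connected divisor $\Sigma$. Let $\iota$ be the composite of the maps $r_t$ along the chain of deformations. Then $\iota_*[\Sigma]=[D]$ and $\Sigma^2=D^2$.

By adjunction, $L=K_{U'}|_\Sigma\cong N_{\Sigma/U'}$ is a square root of $K_\Sigma$, and $\Sigma$ has genus $D^2+1$. Lemma 2.2 gives the parity. By Proposition 4.2, it remains to show that $I_{d[\Sigma]}(U',\theta')=I_d(\Sigma,L)$.

Deform $U'$ to the normal bundle of $\Sigma$. Locally $\theta'=x\,u(x,y)\,dx\wedge dy$ with $u$ a unit. The deformation space has coordinates $(X,y,t)$ with $x=tX$, and the relative form
$$t^{-2}\theta'=X\,u(tX,y)\,dX\wedge dy$$
extends over $t=0$. Its zero divisor is $\Sigma\times\mathbb C$. The fibre at $1$ is $(U',\theta')$, and the fibre at $0$ is the total space of $L$ with its tautological form. Apply Proposition 4.2 near each $t\in[0,1]$. ∎

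Now let $S$ be as in Theorem A, and choose $0\ne\theta\in H^0(S,K)$. Every canonical divisor of a minimal surface of general type is numerically connected [BHPV, VII.6]. So Theorem 5.1 applies to the divisor $D$ of $\theta$.

**The parity.** The sequence $0\to\mathcal O_S\to K\to K|_D\to0$ gives
$$h^0(K|_D)=p_g-1+q-\operatorname{rk}\big(\theta:H^1(\mathcal O_S)\to H^1(K)\big).$$
Under Serre duality, the last map is the alternating form $(a,a')\mapsto\int_S a\wedge a'\wedge\theta$. Its rank is even, so $h^0(K|_D)\equiv\chi(\mathcal O_S)\pmod2$.

**One spin curve and one $\rho$.** The invariant of $S$ in class $\beta$ is obtained by summing $I_b(S,\theta)$ over the classes $b\in H_2(|D|,\mathbb Z)$ that map to $\beta$. By Theorem 5.1, only $b=d[D]$ contributes. The integer $d$ is determined by $\beta$ because $K^2>0$. This proves (1). It also proves (2) and (3) for the spin curve of Theorem 5.1 and $\rho=\iota^*$.

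**All spin curves and all $\rho$.** The moduli space of spin curves of fixed genus $h$ and fixed parity is connected [Co]. By Proposition 4.2, the invariants are preserved by parallel transport in it. Transporting $\iota^*$ gives (2) for every such spin curve, with one $\rho$ satisfying (3).

The spin moduli stack is finite étale over the moduli stack of genus $h$ curves. Its monodromy on $H^1(\Sigma)$ therefore has finite index in $\mathrm{Sp}(2h,\mathbb Z)$, and so is Zariski dense in $\mathrm{Sp}(2h)$. Thus the spin invariants are $\mathrm{Sp}(2h)$-invariant multilinear forms.

By the first fundamental theorem for the symplectic group, their values on homogeneous insertions depend only on:

- the insertions of degree zero;
- the integrals of the insertions of degree two;
- the pairwise intersection numbers of the insertions of degree one.

For insertions $\rho(\gamma_i)$, the last two are $\int_SK\gamma_i$ and $\int_SK\gamma_i\gamma_j$, whichever $\rho$ is chosen. This proves (3). ∎

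## 6. A rigid surface with no reduced canonical divisor

Theorem A cannot be deduced from the reduced case by deforming $S$, as the following Beauville surface shows.

Let $Y$ be the projective Fermat curve $u^7+v^7=1$. Let $(\zeta_1,\zeta_2)\in\mu_7^2$ act on $Y\times Y$ by
$$\big((u,v),(u',v')\big)\longmapsto\big((\zeta_1^{-1}\zeta_2^{-1}u,\ \zeta_1\zeta_2^3v),\ (\zeta_1u',\ \zeta_2v')\big).$$
A nontrivial diagonal automorphism of $Y$ has a fixed point only if one of its two multipliers is $1$ or the two are equal. No nontrivial group element has this property on both factors, so the action is free. The quotient $S$ has ample $K$, with $K^2=32$ and $\chi(\mathcal O_S)=4$. As a Beauville surface, it is the only surface in its deformation class [Ca].

A basis of $H^0(K_Y)$ is $\omega_{a,b}=u^{a-1}v^{b-7}du$, for $a,b\ge1$ and $a+b\le6$. The product $\omega_{a,b}\boxtimes\omega_{a',b'}$ is invariant exactly when
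$$(a',b')\equiv(a-b,\ a+4b)\pmod7 .$$
Checking the fifteen pairs $(a,b)$ leaves
$$\omega_{3,2}\boxtimes\omega_{1,4},\qquad\omega_{4,1}\boxtimes\omega_{3,1},\qquad\omega_{5,1}\boxtimes\omega_{4,2}.$$
All three vanish to order at least two along $u=0$. So every canonical divisor of $S$ is non-reduced. By Theorem A, the invariants of $S$ are those of an even spin curve of genus $33$.
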